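# Fitting Symbolic Ultrametrics and Cographs within a Constant Factor

Claude

*Autonomous unpublished manuscript*

## Abstract

A symbolic ultrametric is given by a rooted tree with colored internal nodes: each pair of leaves receives the color of its lowest common ancestor. Given a coloring $D:\binom V2\to\Sigma$, we seek a symbolic ultrametric that differs from $D$ on as few pairs as possible. With two colors this is Cograph Editing, the problem of making a graph $P_4$-free with the fewest edge insertions and deletions. To our knowledge, no constant-factor approximation was known even in that case.

We use a form of structural clustering, similar in spirit to the one that Carmel, Das, Kipouridis and Pipis use for numerical ultrametrics, and obtain the following.

- We give a deterministic polynomial-time $O(1)$-approximation for fitting symbolic ultrametrics. The constant does not depend on the number of colors.
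- In particular, Cograph Editing has a constant-factor approximation.
- The same structural lemma gives constant-factor approximations for Minimum-Flip Consensus Tree and for Trivially Perfect Editing.

## 1 Introduction

Pairwise data about a hierarchy is often qualitative. Two genes are orthologs if their last common ancestor is a speciation, and paralogs if it is a duplication. The relation between two genes is therefore the label of a node in an unknown tree. Böcker and Dress [BD98] called such relations *symbolic ultrametrics*. With two labels they are exactly the *cographs*, the graphs with no induced path on four vertices [CLS81, HHH+13].

Relations estimated from sequences contain errors, so they must be corrected before a tree can be read off. Finding the smallest correction is a step in phylogenomic pipelines [HWL+15]. It is also one of the basic edge modification problems. Eliminating induced paths on three vertices is Correlation Clustering, and Cograph Editing is the next case.

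The two cases are understood very differently. Correlation Clustering has had a constant-factor approximation since [BBC04]. Its hierarchical version, $\ell_0$ Best-Fit Ultrametrics, has one by Cohen-Addad, Fan, Lee and de Mesmay [CFLM22]. Carmel, Das, Kipouridis and Pipis [CDKP25] obtain a constant factor even in a single streaming pass. For Cograph Editing, every guarantee we are aware of grows with the instance. This paper gives a constant factor, for any number of colors.

### 1.1 Other Related Works

**Cographs and symbolic ultrametrics.** Cograph Editing is NP-hard and fixed-parameter tractable [LWGC12]. It has a kernel with $O(k^3)$ vertices [GHPP13], later improved to $O(k^2\log k)$ [CPT24]. The method of Natanzon, Shamir and Sharan [NSS01] gives a ratio that depends on the maximum degree. Dondi, Lafond and El-Mabrouk [DLE17] give a ratio linear in $n$ that allows arbitrary weights on pairs. They also rule out a constant factor for that weighted problem under the Unique Games Conjecture.

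**Numerical ultrametrics.** Charikar and Gao [CG24] give a 5-approximation for the $\ell_0$ objective, and Fomin, Golovach and More [FGM26] give a polynomial kernel. The first constant factor for $\ell_1$ is in [CDK+21]. In these problems the labels are numbers that must increase toward the root.

**Flips and trivially perfect graphs.** Chen, Eulenstein, Fernández-Baca and Sanderson [CEFS06] studied how to turn a binary matrix into a perfect phylogeny by flipping entries. They proved NP-hardness and gave a ratio that grows with the number of ones per character. Trivially Perfect Editing was proposed as a model of community structure and proved NP-hard by Nastos and Gao [NG13]. It has a polynomial kernel [DP18]. We know of no earlier constant-factor approximation for either problem.

### 1.2 Our Contributions

**Problem:** $\ell_0$ Best-Fit Symbolic Ultrametrics.

**Input:** A set $V$ of $n$ vertices, a finite set $\Sigma$ of colors, and $D:\binom V2\to\Sigma$.

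**Desired Output:** A symbolic ultrametric $T:\binom V2\to\Sigma$ minimizing $\|T-D\|_0$, the number of pairs on which $T$ and $D$ differ.

**Theorem 1.** *There is a deterministic polynomial-time 168-approximation for $\ell_0$ Best-Fit Symbolic Ultrametrics.*

Taking $\Sigma=\{\text{edge},\text{non-edge}\}$ gives the following.

**Corollary 2.** *There is a deterministic polynomial-time 168-approximation for Cograph Editing.*

We then treat two other ways of fitting a tree to binary data. In *Minimum-Flip Consensus Tree* we are given sets $A_1,\dots,A_m\subseteq V$, the columns of a complete binary matrix. We seek sets $B_1,\dots,B_m\subseteq V$ that are laminar (any two are nested or disjoint) and minimize $\sum_j|A_j\triangle B_j|$.

**Theorem 3.** *There is a deterministic polynomial-time 196-approximation for Minimum-Flip Consensus Tree.*

A graph is *trivially perfect* if its edges are the ancestor–descendant pairs of a rooted forest on its vertices. *Trivially Perfect Editing* asks for the fewest edge insertions and deletions that produce such a graph.

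**Theorem 4.** *There is a deterministic polynomial-time 364-approximation for Trivially Perfect Editing.*

Our algorithms are offline, and we have not optimized the constants.

### 1.3 Technique Overview

#### 1.3.1 Why earlier $\ell_0$ approaches do not carry over

The algorithm of [CDKP25], which builds on [CFLM22], divides each set $S$ by *$S$-Structural Clustering*. This subroutine is specified by the structure of its clusters, rather than by its cost. In particular, every vertex is adjacent to most of its cluster. Such a guarantee lets an error be charged once, however many levels the tree has. Our clusters carry a guarantee in a similar spirit, and we borrow the name.

Two features of the numerical setting are missing here. First, colors are unordered and can alternate along a path of the tree, so there are no threshold graphs to cluster. Second, true clusters need not be dense. A star is a connected cograph, and an algorithm that breaks it up has unbounded ratio.

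#### 1.3.2 Our techniques

**Erasures.** We first erase $O(\mathrm{OPT})$ entries so that no small obstruction survives. This is the usual greedy hitting set, which Veldt [Vel22] also applies before pivoting in Correlation Clustering. The remaining entries need not extend to a symbolic ultrametric. Our task is to charge every further change to an erased pair.

**Structural clustering with cores.** We replace density by a weaker requirement. Three quarters of each cluster must form a *core* of diameter at most four, and the core must cover three quarters of each subcluster. Stars qualify. We show that an outside vertex then sees the whole cluster in one color, with no more exceptions than it has erased pairs into the cluster. The bound does not degrade with the depth of nesting. Clusters are also grown bottom-up around cores in [CDK+21], where an LP supplies the cores.

**Division by a pivot.** In place of thresholds, we divide $S$ by the color each vertex has to a pivot $v$, as in exact modular decomposition [EGMS94]. Vertices whose pair with $v$ is erased form one more class. Placing such a vertex $z$ costs roughly the number of vertices on which $z$ and $v$ disagree. Any one of those vertices, used as the pivot, would have separated the erased pair $vz$ for good. Averaging therefore gives a pivot that pays for itself, in the manner of [ACN08, vZW09].

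**Ordering the clusters.** The clusters of the classes are finally hung along the path from $v$ to the root. To order them, we extend an argument of Chudnovsky, Seymour and Sullivan [CSS08] to multipartite digraphs.

## 2 Preliminaries

We write $xy$ for the pair $\{x,y\}$, and $\mathrm{OPT}$ for the optimal cost of the problem under discussion. A map $T:\binom V2\to\Sigma$ is a *symbolic ultrametric* if there is a rooted tree with leaf set $V$ and internal nodes colored from $\Sigma$, such that $T(xy)$ is the color of the lowest common ancestor of $x$ and $y$. Adjacent nodes may have the same color. The restriction of $T$ to a nonempty subset of $V$ is again a symbolic ultrametric.

Fix such a tree and a leaf $v$. For $x\ne v$, let $\lambda(x)$ be the number of edges from $v$ up to the lowest common ancestor of $v$ and $x$. The following is immediate.

**Fact 5.** *If $\lambda(x)>\lambda(y)$, then $T(xy)=T(vx)$. If $\lambda(x)=\lambda(y)$, then $T(vx)=T(vy)$.*

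The symbol $*\notin\Sigma$ denotes an erased value. A function with values in $\Sigma\cup\{*\}$ is *uniform* on a set if it takes at most one value other than $*$ there.

## 3 $\ell_0$ Symbolic Ultrametrics

In this section we prove Theorem 1. Section 3.1 constructs the erased matrix $\widetilde D$. Section 3.2 defines structural clusterings and proves their agreement property. Section 3.3 gives the ordering subroutine, and Section 3.4 presents and analyzes the algorithm.

### 3.1 Construction of the Erased Matrix

**Definition 3.1 (obstruction).** An obstruction consists of a center $v$ and further distinct vertices in one of the following configurations.

1. *Triangle:* vertices $x,y$ such that $D(vx)$, $D(vy)$ and $D(xy)$ are all different.
2. *Path:* vertices $x_0,\dots,x_\ell,y$ with $1\le\ell\le4$, and a color $c$, such that
   - $D(vx_i)=c$ for all $i$, and $D(vy)\ne c$;
   - $D(x_{i-1}x_i)\ne c$ for $1\le i\le\ell$;
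   - $D(yx_0)\ne D(yx_\ell)$.
3. *Cycle:* vertices $x_1,\dots,x_\ell$ with $\ell\in\{3,4\}$, such that $D(x_ix_{i+1})=D(vx_i)\ne D(vx_{i+1})$ for all $i$, with indices modulo $\ell$.

The *pairs* of an obstruction are those named in its conditions. An obstruction has at most 7 vertices and at most 12 pairs.

**Claim 6.** *Every symbolic ultrametric $T$ differs from $D$ on some pair of every obstruction.*

*Proof.* Suppose that $T$ agrees with $D$ on all pairs of an obstruction, and apply Fact 5 at its center.

In a triangle, $\lambda(x)\ne\lambda(y)$. Hence $T(xy)$ equals $T(vx)$ or $T(vy)$, a contradiction.

In a path, $\lambda(x_{i-1})=\lambda(x_i)$ for all $i$, since otherwise $T(x_{i-1}x_i)=c$. Since $T(vy)\neq c$, the value $\lambda(y)$ differs from this common value. If it is larger, then $yx_0$ and $yx_\ell$ both have color $T(vy)$. If it is smaller, both have color $c$. Either case is a contradiction.

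In a cycle, the conditions force $\lambda(x_i)>\lambda(x_{i+1})$ for all $i$, which is impossible. ∎

We greedily choose a maximal family of obstructions with disjoint sets of pairs, in $O(n^7)$ time. Let $X$ be the set of all their pairs. Set $\widetilde D(xy)=*$ for $xy\in X$, and $\widetilde D(xy)=D(xy)$ otherwise. Pairs in $X$ are *erased*, and the others are *known*. Maximality and Claim 6 give the following.

**Corollary 7.** *Every obstruction has an erased pair, and $|X|\le12\,\mathrm{OPT}$.*

### 3.2 Structural Clustering

**Definition 3.2 (cluster).** Clusters are defined recursively. Let $Y$ be a nonempty set, and let $K_1,\dots,K_r$ with $r\ge0$ be disjoint clusters such that
$$|K_i\cap Y|\ge\tfrac34|K_i|\quad\text{for all }i.$$
Then $K=Y\cup K_1\cup\dots\cup K_r$ is a cluster with *core* $Y$ and *children* $K_1,\dots,K_r$. The *cores within $K$* are $Y$ and the cores within its children.

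Every element of $K\setminus Y$ lies in a child, so $|Y|\ge\frac34|K|$.

**Lemma 8 (agreement).** *Let $K$ be a cluster, and let $f:K\to\Sigma\cup\{*\}$ be uniform on every core within $K$. Then there is a color $c$ with*
$$|\{x\in K:f(x)\notin\{c,*\}\}|\le|\{x\in K:f(x)=*\}|.$$

*Proof.* Let $Y$ be the core of $K$. We prove by induction that the inequality holds for every color $c$ with $f(Y)\subseteq\{c,*\}$. Such a color exists by uniformity.

Elements outside the children lie in $Y$ and contribute nothing to the left side. It therefore suffices to prove the inequality, with the same $c$, on each child $K_i$. Let $Y_i$ be the core of $K_i$.

If $f(Y_i)\subseteq\{c,*\}$, we use the induction hypothesis. Otherwise $f(Y_i)\subseteq\{c',*\}$ for some $c'\ne c$, so $f=*$ on $Y\cap Y_i$. Each of $Y$ and $Y_i$ contains at least three quarters of $K_i$. Thus $f=*$ on at least half of $K_i$, and the inequality holds on $K_i$. ∎

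For $S\subseteq V$ and a color $b$, let $G_b[S]$ be the graph on $S$ whose edges are the known pairs of color other than $b$.

**Definition 3.3 (structural clustering).** An *$(S,b)$-structural clustering* is a partition of $S$ into clusters with the following property. For every core within any of these clusters, any two vertices of the core are at distance at most 4 in $G_b[S]$.

Given a pivot $v\in S$, define the *classes*
$$S_c=\{x\in S\setminus\{v\}:\widetilde D(vx)=c\},\qquad c\in\Sigma\cup\{*\}.$$
A *cross pair* is a pair with one end in $S_c$ and the other in $S_{c'}$, for distinct colors $c,c'\in\Sigma$. In particular, cross pairs avoid $S_*$.

**Lemma 9.** *Let $c\ne c'$ be colors, let $K$ be a cluster of an $(S_c,c)$-structural clustering, and let $y\in S_{c'}$. There is a color $P(y,K)$ such that, among the pairs between $y$ and $K$, the number of known pairs of color other than $P(y,K)$ is at most the number of erased pairs.*

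*Proof.* Let $f(x)=\widetilde D(yx)$. Suppose that two vertices of a core within $K$ have different values under $f$, neither of them $*$. They are joined by a path of length at most 4 in $G_c[S_c]$. Together with $v$ and $y$, this is a path obstruction with no erased pair, contrary to Corollary 7. Hence $f$ is uniform on every core within $K$, and Lemma 8 applies. ∎

### 3.3 Ordering a Multipartite Digraph

Chudnovsky, Seymour and Sullivan [CSS08] showed that a digraph with no directed cycle of length at most 3 can be made acyclic by deleting at most as many arcs as it has non-adjacent pairs. We need a version that does not count pairs inside a class. The proof follows their double counting.

**Lemma 10.** *Consider a digraph whose vertices are partitioned into classes. Suppose that every arc joins different classes and that there is no directed cycle of length at most 4. Call a pair from different classes a* gap *if no arc joins it. In polynomial time we can find a linear order in which the number of backward arcs is at most the number of gaps.*

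*Proof.* We use induction on the number of vertices, noting that induced subdigraphs satisfy the hypotheses. If some vertex has no outgoing arc, we put it last and recurse. So assume there is no such vertex.

Write $x\Rightarrow y$ if $x\to y$, or if $x$ and $y$ are in the same class and $x\to w\to y$ for some $w$. Since there are no short cycles, $x\Rightarrow y$ and $y\Rightarrow x$ never both hold. The set $A(x)=\{y:x\Rightarrow y\}$ is nonempty and does not contain $x$. Call a triple $(x,y,z)$ *open* if $x\Rightarrow y\to z$ and $xz$ is a gap.

First, let $y\to z$ be an arc leaving $A(x)$. We check that $(x,y,z)$ is open.

- We have $z\ne x$, since $y\not\Rightarrow x$.
- The vertex $z$ is not in the class of $x$. Otherwise $y$ would be outside that class, giving $x\to y\to z$ and $z\in A(x)$.
- There is no arc $x\to z$, since $z\notin A(x)$.
- There is no arc $z\to x$, since it would close a cycle of length at most 4.

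So the number of arcs leaving $A(x)$ is at most the number of open triples with first vertex $x$.

Second, if $(x,y,z)$ is open, then $z\in A(y)$ and $x\notin A(y)$. So the number of open triples with middle vertex $y$ is at most the number of gaps between $A(y)$ and its complement.

By averaging, some vertex $u$ is the first vertex of no more open triples than it is the middle vertex of. For this $u$, the number of arcs leaving $A(u)$ is at most the number of gaps across the same cut. We order both sides recursively and put $A(u)$ after its complement. The backward arcs across the cut are exactly those leaving $A(u)$, which completes the induction. ∎

### 3.4 Main Algorithm

We first choose the pivot. For $v\in S$, with the classes defined by $v$, let

- $g(v)$ be the number of erased cross pairs;
- $t(v)$ be the number of known pairs $zy$ with $z\in S_*$, $y\in\bigcup_{c\in\Sigma}S_c$ and $D(zy)\ne D(vy)$.

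**Claim 11.** *Every nonempty $S$ contains a vertex $v$ with $t(v)\le2g(v)$.*

*Proof.* Consider the triples in $S$ with one erased pair and two known pairs of different colors. Each contributes 1 to $t$ at both ends of its erased pair, and 1 to $g$ at its third vertex. Nothing else contributes, so $\sum_vt(v)=2\sum_vg(v)$. ∎

**Algorithm 1: $\mathrm{Fit}(S,b)$.** The input is a nonempty set $S$ and a color $b$. The output is a clustering $\mathcal C$ of $S$ and a symbolic ultrametric $T$ on $S$.

1. Choose $v\in S$ with $t(v)\le2g(v)$, and form its classes.
2. Compute $(\mathcal C_c,T_c)=\mathrm{Fit}(S_c,c)$ for each $c\in\Sigma$, and $(\mathcal C_*,T_*)=\mathrm{Fit}(S_*,b)$. Empty classes are skipped and have no clusters.
3. Let $N=\bigcup_{c\in\Sigma\setminus\{b\}}S_c$, the neighborhood of $v$ in $G_b[S]$. Let $W$ be the set of vertices of $S_b\cup S_*$ that have a neighbor in $N$ in that graph.
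4. Call $K\in\mathcal C_b\cup\mathcal C_*$ *near* if $|K\cap W|\ge\frac34|K|$, and *far* otherwise.
5. Form a cluster $K_v$ whose children are the near clusters. Its core consists of $v$, the set $N$, and the vertices of $W$ that lie in near clusters. Let $\mathcal C$ consist of $K_v$ and the far clusters.
6. List the clusters from Step 2 as $K_1,\dots,K_r$, from bottom to top:
   - first the near clusters of $\mathcal C_*$, in any order;
   - then the *middle* clusters, in the order given by Lemma 13 below. These are the near clusters of $\mathcal C_b$ and all clusters of $\mathcal C_c$ for $c\in\Sigma\setminus\{b\}$;
   - last the far clusters, in any order.
7. Let $p_0=v$. For $i=1,\dots,r$, with $K_i\in\mathcal C_c$, create a node $p_i$. Its children are $p_{i-1}$ and the root of a tree for the restriction of $T_c$ to $K_i$. Its color is $c$ if $c\in\Sigma$, and $b$ if $c=*$.
8. Return $\mathcal C$ and the symbolic ultrametric $T$ of the tree rooted at $p_r$.

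We first show that the output has the required structure. This holds for any order of the middle clusters.

**Lemma 12.** *The partition $\mathcal C$ is an $(S,b)$-structural clustering. We have $T(xy)=b$ whenever $x$ and $y$ lie in different clusters of $\mathcal C$. Moreover, $T$ agrees with $T_c$ on every class $S_c$, including $S_*$.*

*Proof.* We use induction on $|S|$. By Step 4, $K_v$ satisfies Definition 3.2. Every vertex of its core is within distance 2 of $v$ in $G_b[S]$. All other cores come from $\mathcal C_b$ or $\mathcal C_*$. They satisfy the distance bound in $G_b[S_b]$ or $G_b[S_*]$, and hence in $G_b[S]$.

For $i<j$, every pair between $K_i$ and $K_j$ receives the color of $p_j$, as does every pair between $v$ and $K_j$. Far clusters come last and their nodes have color $b$. This proves the second statement.

Finally, $T$ copies $T_c$ inside each cluster of $\mathcal C_c$. Between two clusters of $\mathcal C_c$ it uses the color $c$, or $b$ if $c=*$. By induction, so does $T_c$. ∎

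We say that a call *settles* the pairs of $S$ that do not lie inside one class. By Lemma 12, each pair keeps the color it gets in the call that settles it. A *mistake* is a known pair $xy$ with $T(xy)\ne D(xy)$.

Fix one call, and let $U$ be the union of its middle clusters. No pair containing $v$ is a mistake, by Step 7. The other settled pairs are of three kinds:

1. cross pairs inside $U$;
2. pairs between $N$ and the far clusters of $\mathcal C_b$;
3. pairs between $S_*$ and $N\cup S_b$.

Let $g_i$ be the number of erased pairs of kind $i$. The first two kinds make up all cross pairs, so $g(v)=g_1+g_2$. We bound the mistakes of each kind in turn.

**Lemma 13.** *In polynomial time we can order the middle clusters so that there are at most $7g_1$ mistakes of the first kind.*

*Proof.* We first order the vertices of $U$. For a known cross pair $xy$ inside $U$, draw the arc $x\to y$ if $D(xy)=D(vx)$. Every triangle obstruction has an erased pair, so each known cross pair gets exactly one arc. Every cycle obstruction has an erased pair, so there is no directed cycle of length 3 or 4. There are $g_1$ gaps. Lemma 10 therefore gives an order of $U$, which we read from top to bottom, with at most $g_1$ backward arcs.

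Choose a representative of each middle cluster independently and uniformly at random, and order the clusters as their representatives are ordered.

For a cross pair $xy$ inside $U$, with $x$ in the middle cluster $K$, call the ordered pair $(y,x)$ *deviant* if $\widetilde D(xy)\notin\{P(y,K),*\}$. Lemma 12 lets us apply Lemma 9 to each such $y$ and $K$. Summing over them counts each erased pair twice, so there are at most $2g_1$ deviant ordered pairs.

Consider each unordered pair of middle clusters from different classes once, and name its members $K$ and $K'$. Let $\bar x$ and $\bar y$ be their representatives. Let $xy$ be a known pair with $x\in K$ and $y\in K'$. Suppose that none of the following events occurs:

- (a) $(y,x)$ is deviant;
- (b) $\bar xy$ is erased, or $(y,\bar x)$ is deviant, or $(\bar x,y)$ is deviant;
- (c) $\bar x\bar y$ is erased, or $(\bar x,\bar y)$ is deviant, or the arc on $\bar x\bar y$ is backward.

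Then
$$D(xy)=P(y,K)=D(\bar xy)=P(\bar x,K')=D(\bar x\bar y)=T(xy).$$
The last equality holds because a forward arc has the color of the class of its higher end. So every mistake causes one of the three events.

Now sum the probabilities of these events over all $x\in K$ and $y\in K'$. The vertex $\bar x$ is uniform in $K$, and $(\bar x,\bar y)$ is uniform in $K\times K'$. Hence, between $K$ and $K'$:

- each erased pair contributes at most 2, once through (b) and once through (c);
- each deviant ordered pair contributes at most 2, once through (b) and once through either (a) or (c), depending on its direction;
- each backward arc contributes at most 1.

The expected number of mistakes is thus at most $2g_1+4g_1+g_1=7g_1$.

The number of mistakes is a sum of computable terms, each depending on two representatives. The method of conditional expectations therefore finds representatives that meet the bound. ∎

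The next two proofs use the fact that every far cluster $K$ satisfies
$$|K\cap W|\le3\,|K\setminus W|.\tag{1}$$
They also use that $\widetilde D\in\{b,*\}$ on all pairs between $K\setminus W$ and $N$, by the definition of $W$.

**Lemma 14.** *There are at most $6g_2$ mistakes of the second kind.*

*Proof.* Fix a far cluster $K\in\mathcal C_b$ and a vertex $y\in N$. Let $s$ be the number of erased pairs between them. All pairs between them get color $b$ in $T$.

If $P(y,K)=b$, Lemma 9 bounds the number of mistakes by $s$. Otherwise, each pair between $y$ and $K\setminus W$ is either erased or known with a color other than $P(y,K)$. Lemma 9 then gives $|K\setminus W|\le2s$. Every mistake has an end in $K\cap W$, so by (1) there are at most $6s$. Summing over $K$ and $y$ proves the lemma. ∎

**Lemma 15.** *There are at most $3t(v)+3g_3$ mistakes of the third kind.*

*Proof.* Let $z\in S_*$ and $y\in N\cup S_b$. If $y\in S_b$, then $T(zy)=b=D(vy)$. If $y\in N$ and $z$ is in a near cluster, then the cluster of $y$ is higher, so again $T(zy)=D(vy)$. In both cases a mistake is itself a pair counted by $t(v)$.

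It remains to consider the pairs between $N$ and a far cluster $K\in\mathcal C_*$. They all get color $b$. By (1), the number of mistakes among them is at most
$$|K\cap W|\,|N|\le3\,|K\setminus W|\,|N|.$$
Each pair $zy$ with $z\in K\setminus W$ and $y\in N$ is erased or has color $b\ne D(vy)$. It is therefore counted by $g_3$ or by $t(v)$. The pairs charged in different cases, or for different clusters, are distinct. ∎

We can now prove the main result.

*Proof of Theorem 1.* Construct $\widetilde D$, run $\mathrm{Fit}(V,b)$ for an arbitrary color $b$, and output $T$. Each vertex is a pivot exactly once, so there are $n$ calls, and each takes polynomial time.

By Lemmas 13–15 and the choice of pivot, the number of mistakes settled by a call is at most
$$7g_1+6g_2+6(g_1+g_2)+3g_3\le13\,(g_1+g_2+g_3).$$
Each pair is settled by exactly one call, so there are at most $13|X|$ mistakes in total. Adding the erased pairs and using Corollary 7,
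$$\|T-D\|_0\le14|X|\le168\,\mathrm{OPT}.\qquad∎$$

## 4 Minimum-Flip Trees and Trivially Perfect Graphs

In these two problems, sorting by size replaces the pivots. Section 4.1 fits sets that come in a prescribed order, using Lemma 8. Section 4.2 shows that the order by size causes few conflicts, and proves Theorems 3 and 4.

### 4.1 Fitting an Ordered Family

Let $A_1,\dots,A_m\subseteq V$. An *entry* is a pair $(j,z)$ with $j\in[m]$ and $z\in V$. A *conflict* consists of indices $i<j$ and elements $z,z'\in A_j$ with $z\in A_i$ and $z'\notin A_i$. Its entries are the four members of $\{i,j\}\times\{z,z'\}$.

Given a set $X$ of erased entries, let $f_j(z)=*$ if $(j,z)\in X$. Otherwise let $f_j(z)\in\{0,1\}$ indicate whether $z\in A_j$.

**Algorithm 2.** Start with the partition of $V$ into singleton clusters. For $j=m,\dots,1$:

1. Select the current clusters in which $f_j=1$ on at least three quarters of the elements. Let $B_j$ be their union.
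2. If $B_j\ne\emptyset$, replace the selected clusters by one cluster that has them as children and has core $\{z\in B_j:f_j(z)=1\}$.

**Lemma 16.** *For $i<j$, either $B_j\subseteq B_i$ or $B_i\cap B_j=\emptyset$. If $X$ contains an entry of every conflict, then $\sum_j|A_j\triangle B_j|\le7|X|$.*

*Proof.* The first statement holds because clusters are only ever merged.

For the second, consider a current cluster $K$ at the start of step $j$. Each core within $K$ is a singleton or a subset of $f_k^{-1}(1)$ for some $k>j$. Since every conflict has an erased entry, $f_j$ is uniform on these cores.

Let $n_0$, $n_1$ and $s$ count the elements of $K$ where $f_j$ is $0$, $1$ and $*$. Lemma 8 gives $\min\{n_0,n_1\}\le s$. If $K$ is selected, we change $n_0=\min\{n_0,n_1\}\le s$ known entries. If it is not, we change $n_1$ known entries, and $n_1\le3(n_0+s)$. Whichever of $n_0$ and $n_1$ is at most $s$, we get $n_1\le6s$.

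So at most $6|X|$ known entries and at most $|X|$ erased entries change. ∎

### 4.2 Ordering by Size

Call a family of sets *tree-like* if it has two properties:

- (i) the members that contain a given nonempty member form a chain;
- (ii) the intersection of any nonempty subfamily equals the intersection of at most two members of that subfamily.

**Lemma 17.** *Let $E_1,\dots,E_m\subseteq V$ have non-increasing sizes, let $F_1,\dots,F_m\subseteq V$ be tree-like, and let $e_j=|E_j\triangle F_j|$. There is a set $Z$ of at most $6\sum_je_j$ entries with the following property. Whenever $i<j$ and $\emptyset\ne F_i\subseteq F_j$, the set $Z$ contains all of $\{i\}\times(F_j\setminus F_i)$ or all of $\{j\}\times(F_j\setminus F_i)$.*

*Proof.* For such $i$ and $j$, the inequality $|E_j|\le|E_i|$ gives
$$|F_j\setminus F_i|=|F_j|-|F_i|\le e_i+e_j.$$
Choose $k\in\{i,j\}$ with $e_k=\max\{e_i,e_j\}$, and add $\{k\}\times(F_j\setminus F_i)$ to $Z$. This set has at most $2e_k$ entries.

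Now fix $k$. By (i), the sets added with $k$ in the role of $i$ form a chain, so their union has at most $2e_k$ entries. By (ii), the union of the sets added with $k$ in the role of $j$ is the union of at most two of them, so it has at most $4e_k$ entries. ∎

*Proof of Theorem 3.* Sort the sets so that $|A_1|\ge\dots\ge|A_m|$. Let $X$ consist of the entries of a maximal family of entry-disjoint conflicts, and run Algorithm 2. The output is laminar by Lemma 16.

Let $F_1,\dots,F_m$ be an optimal solution. A laminar family is tree-like, because every subfamily is a chain or has two disjoint members. Let $Z$ be given by Lemma 17 with $E_j=A_j$.

Consider a conflict $(i,j,z,z')$ in which the optimum changes no entry. Then $z\in F_i\cap F_j$ and $z'\in F_j\setminus F_i$, so $\emptyset\ne F_i\subseteq F_j$. Thus $Z$ contains $(i,z')$ or $(j,z')$.

It follows that a set of at most $7\,\mathrm{OPT}$ entries meets every conflict. Hence $|X|\le28\,\mathrm{OPT}$, and Lemma 16 bounds the cost by $196\,\mathrm{OPT}$. ∎

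For graphs we apply Lemma 17 to closed neighborhoods, denoted $N[\cdot]$.

**Claim 18.** *In a trivially perfect graph, adjacent vertices have nested closed neighborhoods, and the family of closed neighborhoods is tree-like.*

*Proof.* The set $N[u]$ consists of the vertices comparable with $u$ in the forest. So $N[u]\subseteq N[p]$ when $p$ is an ancestor of $u$, which gives the first statement.

For (i), suppose that $N[p]$ and $N[p']$ both contain $N[u]$. Then $p'\in N[u]\subseteq N[p]$, so $N[p]$ and $N[p']$ are nested.

For (ii), take a nonempty set $Q$ of vertices. Removing from $Q$ an ancestor of another member does not change $\bigcap_{u\in Q}N[u]$. So we may assume that the members are pairwise incomparable, and that there are at least two. If two of them lie in different trees, their closed neighborhoods are disjoint. Otherwise, let $q$ be the lowest common ancestor of $Q$, and take members $u,u'$ below different children of $q$. Then $N[u]\cap N[u']$ consists of $q$ and its ancestors, and these lie in the closed neighborhood of every member of $Q$. ∎

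*Proof of Theorem 4.* Number the vertices of the input graph $G$ as $1,\dots,n$ by non-increasing degree. Let
$$A_u=\{u\}\cup\{z>u:uz\in E(G)\}.$$
Identify each entry $(u,z)$ with $z>u$ with the pair $uz$. We will erase only entries of this form.

A conflict now consists of $w<u$ and $z,z'\in A_u$ with $wz\in E(G)$ and $wz'\notin E(G)$. Its pairs are $wz$, $wz'$, $uz$ and $uz'$, where $uu$ is omitted if it occurs. Let $X$ consist of the pairs of a maximal family of pair-disjoint conflicts. Run Algorithm 2, and output the graph in which $u<z$ are adjacent exactly when $z\in B_u$.

*Feasibility.* A vertex $z$ stays a singleton until step $z$, when it is selected. Hence $u\in B_u\subseteq\{u,\dots,n\}$. By Lemma 16, $z\in B_u$ implies $B_z\subseteq B_u$. Likewise, $z\in B_u\cap B_{u'}$ with $u<u'$ implies $u'\in B_u$. So the relation $z\in B_u$ is the ancestor relation of a forest, and the output is trivially perfect. Its cost is $\sum_u|A_u\triangle B_u|\le7|X|$.

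*Cost.* Let $H$ be an optimal solution, with closed neighborhoods $N[\cdot]$. Apply Lemma 17 with $E_u$ the closed neighborhood of $u$ in $G$ and $F_u=N[u]$. Since $\sum_ue_u=2\,\mathrm{OPT}$, we get $|Z|\le12\,\mathrm{OPT}$. We regard the entries of $Z$ as unordered pairs. Consider a conflict $(w,u,z,z')$ on whose pairs $H$ agrees with $G$.

- Suppose $wu\in E(H)$. Since $z'\in N[u]\setminus N[w]$, Claim 18 gives $N[w]\subseteq N[u]$. Also $z'\ne u$, because $u\in N[w]$. As $w<u$, the set $Z$ contains $wz'$ or $uz'$.
- Suppose $wu\notin E(H)$. Then $z\ne u$, and $z$ is adjacent to both of the non-adjacent vertices $w$ and $u$. Claim 18 gives $N[w]\subseteq N[z]$ and $N[u]\subseteq N[z]$. Hence both $u$ and $z'$ lie in $N[z]\setminus N[w]$. As $w<z$, the set $Z$ contains $wz'$ or $zu$.

So a set of at most $13\,\mathrm{OPT}$ pairs meets every conflict. Therefore $|X|\le52\,\mathrm{OPT}$, and the cost is at most $364\,\mathrm{OPT}$. ∎
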